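\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Spherical sums at the Christ-Kiselev endpoint]{Spherical Fourier sums at the Christ-Kiselev endpoint in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
A strong type $L^2$ inequality is proved for the maximal Fourier operator associated to the filtration of $\mathbb R^n$ by balls. In every dimension, the factor $\log N$ of the Rademacher-Menshov theorem is replaced by $(\log\log N)^4$. The geometric input is the recent square function estimate for the sphere with logarithmic loss. Applications are made to the almost everywhere convergence of spherical partial sums of Fourier integrals and Fourier series.
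\end{abstract}
\maketitle

\section{Introduction}

Christ and Kiselev showed in \cite{CK} that a gain in the Lebesgue index is enough to turn a linear inequality into a maximal one.

\begin{theorem}[Christ-Kiselev]
Suppose $1\le p<q\le\infty$ and $T:L^p_\mu\to L^q_\nu$ is bounded and linear. For any countable chain $\mathcal A$ of measurable sets, the map $f\mapsto\sup_{A\in\mathcal A}|T(f\chi_A)|$ is bounded from $L^p_\mu$ to $L^q_\nu$.
\end{theorem}

Masty{\l}o and Sinnamon \cite{MS} carried this over to quasi-Banach function lattices and applied it to maximal Fourier operators on Lorentz spaces and Wiener amalgams. For the Fourier transform on $L^2$ there is no gain in the index, and the answer depends on the sets. For intervals on the line it is given by Carleson's theorem \cite{Carl}. For concentric balls in $\mathbb R^n$, $n\ge2$, one meets the problem of whether
\[
S_Rf(x)=\int_{|\xi|\le R}\hat f(\xi)e^{2\pi ix\cdot\xi}\,d\xi
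\]
converges to $f$ almost everywhere for every $f\in L^2$. This form of Lusin's conjecture is open, as is its analogue for Fourier series. See \cite{AAP,As}.

The sufficient condition in the literature is $\int|\hat f(\xi)|^2\log^2(2+|\xi|)\,d\xi<\infty$. For series it is a case of the Rademacher-Menshov theorem, and for integrals it is due to Carbery and Soria \cite{CS}. It rests on orthogonality and holds for very general spectral expansions \cite{CDY}. The published conditions with an iterated logarithm that we know of concern thin sets of radii, such as the second-order lacunary sets of \cite{CGMT}.

We replace the logarithm by a power of the iterated logarithm, for all radii and in all dimensions. If $B$ is a unit ball in $\mathbb R^n$, then
\[
\Big\|\sup_{R\le N}|S_Rf|\Big\|_{L^2(B)}\le C_n(\log\log N)^4\|f\|_2,\qquad N\ge16,
\]
and the same bound holds on $\mathbb T^n$. Consequently $\log^2$ may be replaced by $(\log\log)^8$ in the convergence criterion. We do not prove Lusin's conjecture itself. For $n\ge3$ the proof uses one recent result, quoted from the preprint \cite{Te} as Theorem \ref{SF} below.

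The next section turns that result into estimates for tubes and wave packets. The maximal theorem comes after it. Its proof shows that only a power of $\log N$ radii matter near most points, and along most tubes, so that chaining arguments cost only $\log\log N$. The difficulty is that the radii which matter at a point change as the point moves along a tube. We therefore chain twice, first at each point and then along tubes. The first chaining produces weights that are smooth across tubes, and this keeps different directions orthogonal during the second. The last two sections give the consequences for integrals and series.

Several ideas are borrowed. Forests of tiles come from Fefferman \cite{F2}, and the use of the Rademacher-Menshov argument on a few frequencies from Bourgain \cite{Bo}. Random grids are used as in \cite{NTV}. Our two sampling arguments adapt skip lists \cite{Pu} and min-wise sampling \cite{Br}.

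\subsection{Preliminaries}

Throughout, $n\ge2$, $n'=n/(n-1)$, $p=2n'$ and $x=(x',x_n)$. The constants $c$, $C$, and those implied by $\lesssim$ depend only on $n$. The \emph{spectrum} of $f$ is the support of $\hat f$, and $f^*$ is the nonincreasing rearrangement of $f$. If $A$ is a convex set with a center of symmetry, $aA$ is its dilate about that center. Note that $A\subset A'$ implies $aA\subset aA'$ for $a\ge1$.

\begin{theorem}\label{SF}
Let $0<\varepsilon\le1/4$. There is a partition of unity $\{\psi_\tau\}$ on $S^{n-1}$, by smooth bumps adapted to boundedly overlapping caps of radius comparable to $\varepsilon^{1/2}$, with the following property. If $g$ has spectrum in $\{||\xi|-1|\le\varepsilon\}$ and $\widehat{g^\tau}(\xi)=\psi_\tau(\xi/|\xi|)\hat g(\xi)$, then
\[
\|g\|_p\lesssim(\log(1/\varepsilon))^C\Big\|\Big(\sum_\tau|g^\tau|^2\Big)^{1/2}\Big\|_p.
\]
\end{theorem}

For $n=2$ this is the estimate of Fefferman and C\'ordoba \cite{F1,Co}. In general it is due to Temur \cite{Te}, who deduces the estimate for the light cone in $\mathbb R^{n+1}$, with $C=5/p$, from an OpenAI manuscript of October 25, 2026. The form above follows on applying the cone estimate to $g(x)e^{2\pi it}\eta(\varepsilon t)$, where $\eta$ is a Schwartz function with compact spectrum. We use it only in Lemmas \ref{Nik} and \ref{low}.

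\section{Tubes and wave packets}

The $\delta$-tube with center $x$ and slope $v\in\mathbb R^{n-1}$ is
\[
\{y:|y_n-x_n|\le1,\ |y'-x'-(y_n-x_n)v|\le\delta\}.
\]
Let $M_\delta g(x)$ be the supremum of the averages of $|g|$ over these tubes, for $|v|\le1$. The first lemma follows arguments of Carbery \cite{Ca} and Tao \cite{Ta}. We give the proof to keep track of the logarithms.

\begin{lemma}\label{Nik}
If $0<\delta\le1$, then $\|M_\delta g\|_n\lesssim(\log(2/\delta))^C\|g\|_n$.
\end{lemma}
\begin{proof}
We may assume $\delta$ is small. Write $\ell=\log(2/\delta)$. We first show that
\begin{equation}\label{Kak}
\int\Big(\sum_Ta_T\chi_T\Big)^{n'}\lesssim\ell^C\sum_Ta_T^{n'}|T|,\qquad a_T\ge0,
\end{equation}
for $\delta$-tubes with bounded centers and bounded, $\delta$-separated slopes. Dilate the tubes by $\delta^{-2}$ and set $\varepsilon=\delta^4$. Let $x_T$ and $e_T$ be the center and unit direction of $T$. Let $b_T\ge0$ be a bump of integral $1$ adapted to $\{||\xi|-1|\le\varepsilon,\ |\xi/|\xi|-e_T|\le c\delta\}$, and put
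\[
\hat g(\xi)=\sum_T\pm a_T^{1/2}b_T(\xi)e^{-2\pi ix_T\cdot\xi}.
\]
For small $c$, the term of $g$ indexed by $T$ has modulus at least $a_T^{1/2}/2$ on $T$.

Each cap $\tau$ meets the angular supports of $O(1)$ of the $b_T$. Let $a_\tau$ be the sum of the corresponding $a_T$. Since $|x_T|\lesssim\varepsilon^{-1/2}$, we have $|g^\tau|^2\lesssim\delta^{2(n-1)}a_\tau w_\tau$. Here $w_\tau\le1$ decays rapidly off the tube centered at $0$ with direction $\tau$, width $\varepsilon^{-1/2}$ and length $\varepsilon^{-1}$. Also,
\[
\Big(\sum_\tau w_\tau(x)\Big)^{1/(n-1)}\lesssim1+\frac{\varepsilon^{-1}}{|x|+\varepsilon^{-1/2}},
\]
so H\"older's inequality gives $\int(\sum a_\tau w_\tau)^{n'}\lesssim\ell\,\delta^{-2(n+1)}\sum a_\tau^{n'}$. Each $T$ corresponds to $O(\delta^{1-n})$ caps. By Khintchine's inequality and Theorem \ref{SF}, the left side of \eqref{Kak} is at most a multiple of $\ell^C\delta^{2n}\delta^{-2(n+1)}\delta^{1-n}\sum a_T^{n'}$. The dilated tubes have measure comparable to $\delta^{-n-1}$, so \eqref{Kak} holds.

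Next, \eqref{Kak} holds for tubes with $|v|\le1$ whose centers are $\delta$-separated points of $\{x_n=0\}$. Where $|x_n|\le\delta$ these tubes have bounded overlap. Where $r\le|x_n|\le2r$, with $\delta\le r\le1$, dilate by $1/r$ and work in one unit cube at a time. After a translation in $x'$, the relevant centers are bounded. The map $x\mapsto(x'/x_n,1/x_n)$ has Jacobian comparable to $1$ there, and takes the line $x'=a+x_nv$ to the line $x'=v+x_na$. So the case already proved applies, with $\delta/r$ in place of $\delta$. Sum over the cubes and over dyadic $r$.

Finally, $M_\delta g(x',s)$ is controlled by the largest average over $C\delta$-tubes centered at the nearest point of $\delta\mathbb Z^{n-1}\times\{s\}$. By the last paragraph and duality,
\[
\int M_\delta g(x',s)^n\,dx'\lesssim\ell^C\int_{|y_n-s|\le1}|g(y)|^n\,dy.
\]
Integration in $s$ completes the proof.
\end{proof}

Now fix a large integer $K$, a ball $B$ with $|B|\le2^K$, and a point $y\in[-\frac14,\frac14]^n$. Let
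\[
\Omega=\{\xi:\xi_n>0,\ \xi'\in[-\tfrac18,\tfrac18]^{n-1},\ ||\xi|-2n|\le\tfrac18\}.
\]
For $0\le j\le2K$, an \emph{interval} of level $j$ is a dyadic subinterval $I$ of $I_0=2n+y_n+[-\frac12,\frac12)$ of length $2^{-j}$. A \emph{cap} of level $j$ is a dyadic subcube $\theta$ of $y'+[-\frac12,\frac12)^{n-1}$ of side $2^{-\lfloor j/2\rfloor}$. Together they define a \emph{box} of level $j$,
\[
\omega=(\theta,I)=\{\xi:\xi_n>0,\ \xi'\in\theta,\ |\xi|\in I\}.
\]
The \emph{core} of a cap or box is obtained by dilating $\theta$ and $I$ by $1-K^{-2}$. Intervals of level $K$ are \emph{leaves}, and those of lower level are \emph{nodes}. A node $I$ has midpoint $b_I$, left half $I^-$ and right half $I^+$. We write $f_\omega=f_{\theta,I}$ and $f_I$ for the Fourier projections of $f$ to $\omega$ and to $\{|\xi|\in I\}$.

Call $f$ \emph{regular} if $\|f\|_2=1$, its spectrum lies in $\Omega$, and each point of its spectrum in a box $(\theta,I)$ satisfies $\xi'\in(1-2K^{-2})\theta$ and $|\xi|\in(1-2K^{-2})I$. In all lemmas from here on, $f$ is regular.

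Fix $\varphi\ge0$, supported in $[-1,1]^n$, with $\sum_{z\in\mathbb Z^n}\varphi(\cdot-z)=1$ and $|\hat\varphi(\zeta)|\lesssim e^{-c|\zeta|^{1/2}}$. For a box $\omega=(\theta,I)$ of level $j$, let $v_\omega$ be the value of $\xi'/\xi_n$ when $\xi'$ and $|\xi|$ are the centers of $\theta$ and $I$. Then $|v_\omega|\le1$, and $\xi_n+v_\omega\cdot\xi'$ varies by $O(2^{-j})$ on $\omega$. Set
\[
h_j=K^{10}2^{\lfloor j/2\rfloor},\qquad l_j=K^{10}2^j,\qquad
A_\omega x=\Big(\frac{x'-x_nv_\omega}{h_j},\frac{x_n}{l_j}\Big).
\]
A \emph{tile} $P$ of level $j<K$ consists of a box $\omega_P=(\theta_P,I_P)$ of level $j$ and a point $z\in\mathbb Z^n$. Its cutoff and its tube are
\[
\varphi_P(x)=\varphi(A_{\omega_P}x-z),\qquad T_P=\{x:A_{\omega_P}x-z\in[-1,1]^n\}.
\]
The cutoffs of the tiles with a given box sum to $1$. Any axis-parallel cube of side $h_j$ that meets $T_P$ lies in $3T_P$. Every set of tiles below consists of tiles for which $3T_P$ meets $B$. There are $2^{O(K)}$ of these.

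Let $m$ be a large integer depending on $n$. Write $P\le P'$ if $P=P'$, or if the level of $P'$ exceeds that of $P$ by a positive multiple of $m$, $\omega_{P'}\subset\omega_P$, and $3T_P\subset3T_{P'}$. This is a partial order. If $\omega_{P'}\subset\omega_P$, the slopes differ by $O(2^{-j/2})$, where $j$ is the level of $P$, and $l_j2^{-j/2}\lesssim h_j$. So we may fix $m$ such that, when the level of $P'$ exceeds that of $P$ by a positive multiple of $m$,
\begin{equation}\label{order}
\omega_{P'}\subset\omega_P\ \text{ and }\ T_P\cap T_{P'}\ne\emptyset\quad\text{imply}\quad P\le P'.
\end{equation}
Two tiles $P,P'$ of level $j$ are \emph{neighbors} if $3T_P$ meets $3T_{P'}$ and their boxes are within distance $2^{-j/2}$. Let $\widetilde T_P$ be a fixed dilate of $T_P$, large enough to contain $3T_{P'}$ for all neighbors $P'$. A tile has $O(1)$ neighbors with any given interval.

With $w_P(x)=(1+|A_{\omega_P}x-z|)^{-10n}$, define
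\[
\mathcal Ng(x)=\sup_{P:\,x\in\widetilde T_P}\frac1{|T_P|}\int|g|w_P.
\]
Applying Lemma \ref{Nik} to each level and each dyadic dilate of the tubes, we get
\begin{equation}\label{N}
\|\mathcal Ng\|_n\lesssim K^C\|g\|_n.
\end{equation}

A quantity is \emph{negligible} if it is $O(e^{-cK^3})$. A sum of $2^{O(K)}$ negligible terms is negligible, and \emph{we omit negligible terms from estimates}. A function is \emph{concentrated} on a set if it differs negligibly, in $L^2$ and in $L^p$, from a function with spectrum in a compact subset of that set. A \emph{weight of level $j$} is a function $0\le k\le1$ that extends holomorphically, in each of $x_1,\dots,x_{n-1}$ separately, to the strip $|\operatorname{Im}x_i|<h_j$, and is bounded there by $2^{K+1}$.

\begin{lemma}\label{spec}
\begin{itemize}
\item[{\rm(i)}] Multiply $f_\omega$ by the cutoffs of at most three tiles, each of level at least $j$ and with box containing $\omega$. The product is concentrated on the core of every box of level at most $j+m$ that contains $\omega$.
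\item[{\rm(ii)}] Let $k$ be a weight of level $j$ and let $\|U\|_2,\|V\|_2\le2^{O(K)}$. If $U$ and $V$ are concentrated where $\xi'$ lies in the cores of two different caps of level $j$, then $\int kU\overline V$ is negligible.
\end{itemize}
\end{lemma}
\begin{proof}
Truncating $\hat\varphi$ to $|\zeta|\le K^6$ changes each cutoff negligibly in $L^\infty$. A truncated cutoff of level $i\ge j$ and slope $v$ has frequencies $\Delta$ with $|\Delta'|\lesssim K^{-4}2^{-i/2}$ and $|\Delta_n+v\cdot\Delta'|\lesssim K^{-4}2^{-i}$. For $\xi\in\omega$ we have $|\xi'/\xi_n-v|\lesssim2^{-i/2}$, so $|\xi\cdot\Delta|+|\Delta|^2\lesssim K^{-4}2^{-i}$. Thus the multiplications move $\xi'$ by $O(K^{-4}2^{-j/2})$ and $|\xi|$ by $O(K^{-4}2^{-j})$. Since $f$ is regular, (i) follows.

In (ii), the cores are separated by at least $K^{-2}2^{-\lfloor j/2\rfloor}$ in some coordinate $\xi_i$. Replace $U$ and $V$ by their approximants, and move the contour in $x_i$ a distance $h_j/2$ in the appropriate direction. The Cauchy-Schwarz inequality and Plancherel's theorem bound the integral by $2^{O(K)}e^{-\pi K^8}$.
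\end{proof}

A \emph{packet} on a tile $P$ of level $j$ is a function $g_P=\varphi_P\sum_\omega c_\omega f_\omega$. The sum is over the boxes $\omega\subset\omega_P$ of level $j+m$. Each $c_\omega$ is either $0$, or $1$ minus a possibly empty sum of cutoffs of distinct tiles with box $\omega$. The basic examples are
\[
f_P^\pm=\varphi_Pf_{\theta_P,I_P^\pm}.
\]
A packet is concentrated on $\omega_P$, and $|g_P|\le\alpha_P\chi_{T_P}$, where $\alpha_P=\sum_\omega\sup_{T_P}|f_\omega|$. The function $f_\omega\circ A_{\omega_P}^{-1}$ has spectrum in a cube of side $O(K^{10})$. So the Plancherel-P\'olya inequality gives, for each node $J$,
\begin{equation}\label{alpha}
\sum_{I_P=J}\alpha_P^2|T_P|\lesssim K^C\|f_J\|_2^2.
\end{equation}
If $\mathcal S$ is a set of tiles with interval $J$, orthogonality of the caps and bounded overlap of the tubes in each cap give
\begin{equation}\label{L2}
\Big\|\sum_{P\in\mathcal S}f_P^\pm\Big\|_2^2\lesssim\sum_{P\in\mathcal S}\|f_P^\pm\|_2^2\le\|f_J\|_2^2.
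\end{equation}

There is also a local form of orthogonality. Let $\mathcal S$ be a set of tiles of level $j$, each with at most $\mu$ neighbors in $\mathcal S$. For any axis-parallel cube $Q$ of side $h_j$,
\begin{equation}\label{local}
\int_Q\Big|\sum_{P\in\mathcal S}g_P\Big|^2\lesssim\mu|Q|\sum_{P\in\mathcal S,\ T_P\cap Q\ne\emptyset}\alpha_P^2.
\end{equation}
To see this, drop the packets whose tubes miss $Q$. Multiply the rest by a function $\eta$ with spectrum in $\{|\xi|\lesssim1/h_j\}$ such that $|\eta|\ge1$ on $Q$ and $\|\eta\|_2^2\lesssim|Q|$. Then apply Plancherel's theorem.

The last lemma of this section is a weak inequality of Mizohata-Takeuchi type; compare \cite{CIW}. Any positive power of the density will serve, provided the loss is polynomial in $K$.

\begin{lemma}\label{low}
Let $\mathcal S$ be a set of tiles with interval $J$, and let $0<\delta<1$. If $|G\cap3T_P|\le\delta|T_P|$ for all $P\in\mathcal S$, then any packets on these tiles satisfy
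\[
\int_G\Big|\sum_{P\in\mathcal S}g_P\Big|^2\lesssim K^C\delta^{1/(2n)}\|f_J\|_2^2.
\]
\end{lemma}
\begin{proof}
Let $j$ be the level of $J$. Discard the tiles with $\alpha_P^2\le e^{-K^3}$, whose contribution is negligible. Set $\sigma=\sum\alpha_P^2\chi_{T_P}$ and $a=\int\sigma$. By \eqref{alpha} it is enough to obtain the bound $K^C\delta^{1/(2n)}a$.

Partition $\mathbb R^n$ into cubes $Q$ of side $h_j$, and call $Q$ thick if $|G\cap Q|>\delta^{1/2}|Q|$. The thick cubes that meet $T_P$ have total measure at most $\delta^{1/2}|T_P|$. By \eqref{local}, the thick cubes contribute $O(\delta^{1/2}a)$. Let $G_0$ be the part of $G$ in the other cubes.

Sort the tiles into $O(K^3)$ groups $\mathcal S_\lambda$, where $\lambda$ is a power of $2$ and a median of $\sigma$ on $T_P$ lies in $[\lambda,2\lambda)$. Let $g_\lambda=\sum_{\mathcal S_\lambda}g_P$. For $P\in\mathcal S_\lambda$ we have $\mathcal N\chi_{\{\sigma\ge\lambda\}}\ge c$ on $3T_P$. So \eqref{N} gives
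\begin{equation}\label{thin}
\Big|G_0\cap\bigcup_{\mathcal S_\lambda}T_P\Big|\le\delta^{1/2}\Big|\bigcup_{\mathcal S_\lambda}3T_P\Big|\lesssim K^C\delta^{1/2}a/\lambda.
\end{equation}

Now apply Theorem \ref{SF}, with $\varepsilon=2^{-j-2}$, to a dilate of $g_\lambda$. Each $\tau$ meets $O(1)$ of the boxes $(\theta,J)$, and conversely. After a smooth radial cutoff, the multiplier $\psi_\tau$ has an $L^1$-normalized kernel adapted to a tube of width $2^{j/2}$ and length $2^j$ in the corresponding direction. It takes a packet in such a box to a function bounded by $C\alpha_Pw_P$. Hence
\[
\|g_\lambda\|_p^2\lesssim K^C\Big\|\sum_{\mathcal S_\lambda}\alpha_P^2w_P\Big\|_{n'}.
\]
At least half of each of these tubes lies in $\{\sigma\le2\lambda\}$. So for $h\ge0$,
\[
\int h\sum_{\mathcal S_\lambda}\alpha_P^2w_P\le2\int_{\{\sigma\le2\lambda\}}\sigma\,\mathcal Nh\lesssim K^C\lambda^{1/n}a^{1/n'}\|h\|_n.
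\]
Thus $\|g_\lambda\|_p^2\lesssim K^C\lambda^{1/n}a^{1/n'}$. H\"older's inequality and \eqref{thin} yield $\int_{G_0}|g_\lambda|^2\lesssim K^C\delta^{1/(2n)}a$. Summing over the groups completes the proof.
\end{proof}

\section{A maximal theorem for the filtration by balls}

Here is the main result.

\begin{theorem}\label{main}
Let $n\ge2$ and $N,r>0$. If $B\subset\mathbb R^n$ is a ball of radius $r$, then for all $f\in L^2(\mathbb R^n)$,
\[
\Big\|\sup_{R\le N}|S_Rf|\Big\|_{L^2(B)}\lesssim(\log\log(16+rN))^4\|f\|_2.
\]
\end{theorem}

It will be deduced from a rearrangement inequality, stated in the setting of Section 2.

\begin{theorem}\label{key}
There is a constant $C_0$ with the following property. Let $f$ be regular and let $F=\chi_B\max_I|S_{b_I}f|$, the maximum being over all nodes. Then for $0<t\le|B|$,
\[
\int_{K^{-2}t}^t(F^*)^2\lesssim(\log K)^8\int_{K^{-C_0}t}^{K^{C_0}t}(f^*)^2+K^{-4}.
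\]
\end{theorem}

Both proofs come after Lemmas \ref{chain} and \ref{forest}, which contain the two chaining arguments. A \emph{block} is a dyadic interval of integers in $[0,2K]$. Every interval of such integers is a disjoint union of $O(\log K)$ blocks, and every integer lies in $O(\log K)$ blocks.

First comes the chaining at a point. Suppose a bounded measurable set $G_I$ is given for each node $I$. If $I$ has level $j$, put
\begin{equation}\label{rho}
\rho_I(x)=2^{n-1}\int_{\mathbb R^{n-1}}\chi_{G_I}(x'-z,x_n)\prod_{i<n}\frac{h_j}{\pi(z_i^2+h_j^2)}\,dz.
\end{equation}
Let $\nu_J=\sum_{I\subset J}\rho_I$ and $\nu=\nu_{I_0}$.

Fix $x$ and an integer $s\ge0$. Mark the nodes $I$, and their midpoints, independently with probabilities $1-\exp(-2^{-s}\rho_I(x))$. For a marked midpoint $b$, let $\mathcal J_b$ be the set of nodes $J$ such that $b\ge b_J$ and $b$ is the smallest marked midpoint interior to $J$. For a family $g=(g_J)$ of numbers, define a seminorm by
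\[
(\|g\|_{x,s}^-)^2=\mathbb E\sum_b\Big|\sum_{J\in\mathcal J_b}g_J\Big|^2=\sum_{J,J'}k_{J,J'}(x)g_J\overline{g_{J'}}.
\]
The sets $\mathcal J_b$ are disjoint, so $k_{J,J'}(x)$ is the probability that $J$ and $J'$ belong to the same one. Define $\|g\|_{x,s}^+$ in the same way with left and right exchanged. Every statement below about the minus sign has a mirror image with the same proof.

\begin{lemma}\label{chain}
\begin{itemize}
\item[{\rm(i)}] If $\nu(x)\le L$ and $\rho_I(x)\ge1$, then
\[
|S_{b_I}f(x)|\le2\sum_{0\le s\le\log_2(10L)}\ \sum_\pm\|(f_{J^\pm}(x))_J\|_{x,s}^\pm.
\]
\item[{\rm(ii)}] $k_{J,J'}=0$ if $J$ and $J'$ are disjoint. If $J'\subset J$ and $J$ has level $j$, then $k_{J,J'}$ is a weight of level $j$. Also, $k_{J,J}\le\nu_J$.
\item[{\rm(iii)}] Let $d$ be a leaf and let $J_j$ be the node of level $j$ containing it. Put $k_j=k_{J_j,J_j}$ and $D^\pm=\{j:d\subset J_j^\pm\}$. Then $\sum_{j\in D^-}k_j\le1$. If $g$ is supported on the nodes $J_j$, then
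\[
(\|g\|_{x,s}^-)^2\lesssim\log K\sum_{\text{\rm blocks }D}\Big|\sum_{j\in D\cap D^+}g_{J_j}\Big|^2+\sum_{j\in D^-}k_j(x)|g_{J_j}|^2.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Call $(a,b)$ a gap if $b$ is a marked midpoint and $a$ is the preceding one, or the left end of $I_0$ if there is none. Let $z$ be the coarsest dyadic point in $[a,b]$. If $z<b$, then up to endpoints $(z,b)$ is the disjoint union of the $J^-$ with $J\in\mathcal J_b$. If $a<z$, the mirror image statement holds for $(a,z)$. Hence, if $Y_s$ is the maximum of $|S_bf(x)-S_af(x)|$ over all gaps,
\[
\mathbb EY_s\le\sum_\pm\|(f_{J^\pm}(x))_J\|_{x,s}^\pm.
\]

Couple the markings for different $s$ by giving each node $J$ an independent standard exponential variable, and marking $J$ when that variable is at most $2^{-s}\rho_J(x)$. Given the marks at stage $s$, they survive to stage $s+1$ independently, each with probability at least $1/2$. Let $c_s$ be the largest midpoint not exceeding $b_I$ that is marked at stage $s$, or the left end of $I_0$ if there is none. Given the marks at stage $s$, the expected number of gaps between $c_{s+1}$ and $c_s$ is at most $1$. Therefore
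\[
\mathbb E|S_{c_s}f(x)-S_{c_{s+1}}f(x)|\le\mathbb EY_s.
\]
With probability at least $1-e^{-1}-\frac1{10}>\frac12$, we have $c_0=b_I$ and nothing is marked at stage $\lceil\log_2(10L)\rceil$. On that event the differences telescope to $S_{b_I}f(x)$. This proves (i).

Nodes in $\mathcal J_b$ contain $b$, so they are nested. If $J'\subset J$, then $k_{J,J'}$ is a sum, over certain nodes $I\subset J'$, of the terms
\[
\big(1-\exp(-2^{-s}\rho_I)\big)\exp\Big(-2^{-s}\sum_{I'\subset J,\ b_{I'}<b_I}\rho_{I'}\Big).
\]
The function $h/(z^2+h^2)$ has positive real part when $|\operatorname{Im}z|<h$. So each $\rho$ appearing here extends to $|\operatorname{Im}x_i|<h_j$ with nonnegative real part, and each term is bounded there by $2$. A node $J$ lies in some $\mathcal J_b$ exactly when $J$ contains a marked node and $J^-$ does not. Thus $k_{J,J}\le\nu_J$, and (ii) is proved.

The same description shows that at most one $J_j$ with $j\in D^-$ lies in $\bigcup_b\mathcal J_b$. This gives the first claim of (iii) and the second term of its estimate. If $i<j<l$ belong to $D^+$ and $J_i,J_l\in\mathcal J_b$, then $b\in J_j^+$, so $J_j\in\mathcal J_b$. Hence the sets $\{j\in D^+:J_j\in\mathcal J_b\}$ are the intersections of $D^+$ with disjoint intervals. Split these intervals into blocks and use the Cauchy-Schwarz inequality to get the first term.
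\end{proof}

Next comes the chaining along tubes. A \emph{forest} is a set $\mathcal C$ of tiles, with levels congruent modulo $m$, together with a leaf $d(P)\subset I_P$ for each $P\in\mathcal C$, called its \emph{label}. We require that comparable tiles have the same label, and that $\mathcal C$ be \emph{convex}: if $P\le P'\le P''$ and $P,P''\in\mathcal C$, then $P'\in\mathcal C$.

When discussing a forest we consider only levels in its residue class. For a box $\omega$ of level $l\ge m$, let $\hat\omega$ be the box of level $l-m$ containing it. Put
\[
\Phi_\omega=\sum_{P\in\mathcal C,\ \omega_P=\omega}\varphi_P,\qquad a_\omega=\Phi_{\hat\omega}(1-\Phi_\omega),\qquad u_{\mathcal C}=\sum_\omega a_\omega f_\omega.
\]
Observe that $u_{\mathcal C}$ is a sum of packets, one on each tile of $\mathcal C$.

\begin{lemma}\label{forest}
Let $\mathcal C$ be a forest whose tubes lie in a set $X$, and let $g_J=\sum_{P\in\mathcal C,\ I_P=J}f_P^-$. For every $s$ and every measurable set $G$,
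\[
\int(\|g(x)\|_{x,s}^-)^2\,dx\lesssim(\log K)^2\big(\|f\|_{L^2(X\setminus G)}^2+\|u_{\mathcal C}\|_{L^2(G)}\big).
\]
\end{lemma}
\begin{proof}
By \eqref{order} and convexity,
\begin{equation}\label{convex}
\omega''\subsetneq\omega'\subsetneq\omega\ \text{ and }\ \Phi_\omega(x)\Phi_{\omega''}(x)>0\quad\text{imply}\quad\Phi_{\omega'}(x)=1.
\end{equation}
So $a_\omega a_{\omega'}=0$ if $\omega'\subset\omega$ and their levels differ by at least $2m$. Also, $a_\omega f_\omega$ is concentrated on $\omega$. Taking alternate levels therefore splits the functions $a_\omega f_\omega$ into two orthogonal families, up to negligible errors. With $\beta=\sum_\omega\int a_\omega|f_\omega|^2$, we get $\|u_{\mathcal C}\|_2^2\le2\beta$ and
\[
\beta=\int u_{\mathcal C}\overline f\le\|u_{\mathcal C}\|_2\|f\|_{L^2(X\setminus G)}+\|u_{\mathcal C}\|_{L^2(G)}.
\]
Thus $\beta\lesssim\|f\|_{L^2(X\setminus G)}^2+\|u_{\mathcal C}\|_{L^2(G)}$, and it suffices to bound the integral in the lemma by $C(\log K)^2\beta$.

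The tiles with label $d$ form a forest $\mathcal C^d$. We attach the superscript $d$ to the objects built from it. By \eqref{order}, $\Phi_{\hat\omega}^d\Phi_\omega^{d'}=0$ for $d\ne d'$. Hence $\sum_da_\omega^d=a_\omega$ and $\sum_d\beta^d=\beta$.

We first separate the labels. The integral to be estimated is
\[
\sum_{P,P'\in\mathcal C}\int k_{I_P,I_{P'}}f_P^-\overline{f_{P'}^-}.
\]
Consider a term in which the labels differ and $P'$ has the higher level. It vanishes unless $I_{P'}\subset I_P$. If $\theta_{P'}\not\subset\theta_P$, it is negligible by Lemmas \ref{spec} and \ref{chain}(ii). Otherwise the tubes are disjoint, by \eqref{order}, and it vanishes.

The terms with equal levels sum to $\sum_J\int k_{J,J}|g_J|^2$. By Lemma \ref{spec},
\[
\int k_{J,J}|g_J|^2=\sum_\theta\int k_{J,J}\Big(\sum_d\Phi^d_{(\theta,J)}\Big)^2|f_{\theta,J^-}|^2\lesssim\sum_d\int k_{J,J}|g_J^d|^2,
\]
because only $O(1)$ terms of the inner sum are nonzero at any point. So it remains to prove, for each $d$, that
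\begin{equation}\label{tree}
\int(\|g^d(x)\|_{x,s}^-)^2\,dx+\sum_J\int k_{J,J}|g_J^d|^2\lesssim(\log K)^2\beta^d.
\end{equation}

Fix $d$, drop the superscript, and use the notation of Lemma \ref{chain}(iii). Let $u_l$ be the sum of $a_\omega f_\omega$ over the boxes of level $l$. Let $y_j$ be the part of $u_{j+m}$ coming from boxes whose interval lies in the half of $J_j$ that does not contain $d$. For these boxes $\Phi_\omega=0$, so $a_\omega=\Phi_{\hat\omega}$. Consequently, with $z_j=\sum_\theta\Phi_{(\theta,J_j)}f_{\theta,J_j}$,
\[
g_{J_j}=y_j\quad(j\in D^+),\qquad g_{J_j}=z_j-y_j\quad(j\in D^-).
\]
The orthogonality of the $a_\omega f_\omega$ gives $\sum_j(\|y_j\|_2^2+\|u_{j+m}\|_2^2)\lesssim\beta$. With $U_D=\sum_{l\in D}u_l$, it also gives
\begin{equation}\label{blocks}
\sum_{\text{blocks }D}\Big(\Big\|\sum_{j\in D\cap D^+}y_j\Big\|_2^2+\|U_D\|_2^2\Big)\lesssim\beta\log K.
\end{equation}
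By Lemma \ref{chain}(iii), \eqref{tree} now reduces to
\begin{equation}\label{exit}
\sum_{j\in D^-}\int k_j|z_j-u_{j+m}|^2\lesssim(\log K)^2\beta.
\end{equation}

Take boxes $\omega_j\supset\omega_{j+m}\supset\cdots$, indexed by level and ending at the first level that is at least $K$. There $\Phi$ vanishes. At points where $\Phi_{\omega_j}>0$, \eqref{convex} shows that $a_{\omega_{l+m}}=\Phi_{\omega_l}-\Phi_{\omega_{l+m}}$ for $l\ge j+m$. Therefore
\[
\Phi_{\omega_j}=a_{\omega_{j+m}}+\Phi_{\omega_j}\sum_{l\ge j+2m}a_{\omega_l}.
\]
Multiply by the projection of $f$ to the last box and sum over all such sequences. The result is
\[
z_j-u_{j+m}=\sum_\theta\Phi_{(\theta,J_j)}\sum_{l\ge j+2m}u_{l,\theta},
\]
where $\theta$ runs over the caps of level $j$ and $u_{l,\theta}$ is the part of $u_l$ coming from boxes with cap inside $\theta$.

Split the range of $l$ into $O(\log K)$ blocks $D$, and write $U_{D,\theta}=\sum_{l\in D}u_{l,\theta}$. Since $k_j$ is a weight of level $j$ and $0\le\Phi\le1$, two applications of Lemma \ref{spec} give
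\[
\int k_j\Big|\sum_\theta\Phi_{(\theta,J_j)}U_{D,\theta}\Big|^2\le\sum_\theta\int k_j|U_{D,\theta}|^2=\int k_j|U_D|^2.
\]
As $\sum_{j\in D^-}k_j\le1$, the left side of \eqref{exit} is at most $C\log K\sum_D\|U_D\|_2^2$. Now \eqref{blocks} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{key}$]
Let $E\subset B$ be a set of measure $t$ on which $F$ takes its largest values. Let $G$ be a set of measure $K^{-C_0}t$ on which $|f|$ takes its largest values, where $C_0$ is chosen below. It suffices to find sets $Z$ and $X$, with $|Z|\le K^{-2}t$ and $|X|\le K^{C_0}t/2$, such that
\begin{equation}\label{goal}
\|F\|_{L^2(E\setminus Z)}\lesssim(\log K)^4\|f\|_{L^2(X\setminus G)}+K^{-2}.
\end{equation}
Fix a negative power $\delta$ of $K$ for which the bound in Lemma \ref{low} is $O(K^{-10}\|f_J\|_2^2)$.

\emph{Step 1: Few radii matter at most points.} For $x\in E$, choose measurably a leaf $\ell(x)$ whose left end attains the maximum defining $F(x)$. Then
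\begin{equation}\label{linear}
F(x)=\Big|\sum_{I:\ \ell(x)\subset I^+}f_{I^-}(x)\Big|.
\end{equation}
Set $E_I=\{x\in E:\ell(x)\subset I\}$, so that $\sum_I|E_I|=Kt$. Call $P$ \emph{dense} if $|E_{I_P}\cap3T_P|>\delta|T_P|$. Let $G_I$ be the union of the sets $3T_P$ over the dense tiles with $I_P\subset I$, and define $\rho_I$ by \eqref{rho}. By \eqref{N}, $|G_I|\lesssim K^C|E_I|$. Hence $\int\nu\lesssim K^Ct$.

For $x\in E$, let $I(x)$ be the smallest node containing $\ell(x)$ that is the interval of a dense tile $P$ with $x\in T_P$. The cross-section of $3T_P$ through $x$ contains the cube about $x'$ of half-side $h_j$, where $j$ is the level of $P$. So $\rho_I(x)\ge1$ for all nodes $I\supset I(x)$. The terms of \eqref{linear} with $I\supset I(x)$ sum to $0$ or to $S_{b_I}f(x)$ for one of these nodes.

In the remaining terms, or in all terms if $I(x)$ does not exist, $f_{I^-}(x)$ is the sum of $f_P^-(x)$ over the tiles with interval $I$ that are not dense. The sets $E_I$ of one level are disjoint. So by Lemma \ref{low} these terms contribute $O(K^{-5})$ in $L^2(E)$ at each level. Therefore
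\begin{equation}\label{few}
F(x)\le\max_{I:\ \rho_I(x)\ge1}|S_{b_I}f(x)|+e(x),\qquad\|e\|_{L^2(E)}\lesssim K^{-4},
\end{equation}
where an empty maximum is $0$.

\emph{Step 2: The exceptional set.} Let $H_J=\{\nu_J>K^{-10}\}$. Then $\sum_J|H_J|\le K^{11}\int\nu$. Call $P$ \emph{active} if $|H_{I_P}\cap3T_P|>\delta|T_P|$, and put
\[
\Gamma(x)=\#\{I_P:P\text{ is active and }x\in\widetilde T_P\},\qquad X=\{\Gamma>0\}.
\]
By \eqref{N}, $|X|\le\int\Gamma\lesssim K^Ct$.

Let $C_1$ exceed the exponents of $K$ in \eqref{alpha} and Lemma \ref{low} by $22$. We make three choices in turn, using Chebyshev's inequality and \eqref{N}.
\begin{itemize}
\item[(a)] Take a power $L$ of $K$ with $|\{\nu+\Gamma>L\}|\le K^{-3}t$. Set $\delta_1=K^{-C_1}/L$.
\item[(b)] Take a power $L_1$ of $K$ such that $W=\{\Gamma>L_1\}$ satisfies $|\{\mathcal N\chi_W>\delta_1\}|\le K^{-3}t$. Set $\delta_2=(K^{C_1}L_1)^{-2n}$.
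\item[(c)] Take $C_0$ so large that $|\{\mathcal N\chi_G>\delta_2\}|\le K^{-3}t$ and $|X|\le K^{C_0}t/2$.
\end{itemize}
All the exponents depend only on $n$. Define
\[
Z=\{\nu+\Gamma>L\}\cup\{\mathcal N\chi_W>\delta_1\}\cup\{\mathcal N\chi_G>\delta_2\}.
\]
By \eqref{few}, Lemma \ref{chain}(i) and symmetry, \eqref{goal} will follow if, for each $s$,
\begin{equation}\label{goal2}
\Big(\int_{E\setminus Z}\big(\|(f_{J^-}(x))_J\|_{x,s}^-\big)^2dx\Big)^{1/2}\lesssim(\log K)^3\|f\|_{L^2(X\setminus G)}+K^{-4}.
\end{equation}
On $B$ we have $f_{J^-}=\sum_{I_P=J}f_P^-$. We partition the tiles and apply the triangle inequality to the left side of \eqref{goal2}.

\emph{Step 3: Partition into forests.} For a tile $P$, let
\[
\Lambda(P)=\{I_{P'}:P'\ge P\text{ and }P'\text{ is active}\}.
\]
Tiles with $\Lambda(P)=\emptyset$ are not active. Let $g_J$ be their part of $f_{J^-}$. We have $k_{J,J}\le K^{-10}+\chi_{H_J}$. So \eqref{L2} and Lemma \ref{low} give $\sum_J\int k_{J,J}|g_J|^2\lesssim K^{-10}$, the sum being over one level. These tiles therefore contribute $O(K^{-4})$ to \eqref{goal2}. Tiles for which $3T_P$ misses $B\setminus Z$ contribute nothing.

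Let $\mathcal P$ be the set of remaining tiles. If $P\le P'$, then $\Lambda(P')\subset\Lambda(P)$ and $3T_P\subset3T_{P'}$. Hence $\mathcal P$ is convex. Also $\#\Lambda(P)\le\Gamma$ throughout $3T_P$. So each $P\in\mathcal P$ has $T_P\subset X$ and $1\le\#\Lambda(P)\le L$.

Give the nodes independent random heights in $\{0,1,\dots\}$, each at least $i$ with probability $2^{-i}$. For $P\in\mathcal P$, let $i(P)$ be the greatest height in $\Lambda(P)$, and let $\Sigma(P)$ be the set of nodes in $\Lambda(P)$ of that height. The \emph{rank} of $P$ is the pair $(i(P),\#\Sigma(P))$, and ranks are ordered lexicographically. If $P\le P'$, the rank of $P$ is at least that of $P'$, and equality forces $\Sigma(P)=\Sigma(P')$.

Call $P$ \emph{bad} if an entry of its rank exceeds $q$. The probability that $i(P)>q$ is at most $L2^{-q}$. Given that a node has height at least $i$, it has height exactly $i$ with probability $1/2$. So the probability that $i(P)=i$ and $\#\Sigma(P)>q$ is at most $2^{-q}$. Thus $P$ is bad with probability at most $(L+q+1)2^{-q}$. Take $q=O(\log K)$ to make this at most $K^{-11}$.

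Since $\sum_P\|f_P^-\|_2^2\le K$, we may fix the heights so that the sum over bad tiles is at most $K^{-10}$. By \eqref{L2}, the bad tiles then contribute $O(K^{-4})$ to \eqref{goal2}.

Partition the other tiles of $\mathcal P$ by rank and by level modulo $m$. There are $O((\log K)^2)$ classes, and each is convex because rank is monotone. Label $P$ by the leftmost leaf contained in a member of $\Sigma(P)$. This leaf lies in $I_P$, and comparable tiles in a class have the same label. So each class $\mathcal C$ is a forest. By Lemma \ref{forest}, \eqref{goal2} follows once we show that
\begin{equation}\label{onG}
\|u_{\mathcal C}\|_{L^2(G)}\lesssim K^{-10}.
\end{equation}

\emph{Step 4: Proof of \eqref{onG}.} Write $u_{\mathcal C}=\sum_{P\in\mathcal C}g_P$ as a sum of packets, and let $\mathcal S$ be the set of tiles in $\mathcal C$ of one level $j$. Each $P\in\mathcal S$ lies below an active $P'$, for which $I_{P'}\subset I_P$ and $\widetilde T_P\subset\widetilde T_{P'}$. Hence
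\begin{equation}\label{count}
\#\{I_P:P\in\mathcal S,\ x\in\widetilde T_P\}\le\Gamma(x)\quad\text{for all }x.
\end{equation}
For $P\in\mathcal S$, the set $3T_P$ contains a point outside $Z$. Applying \eqref{count} at that point shows that $P$ has $O(L)$ neighbors in $\mathcal S$. The same point shows that
\[
|W\cap3T_P|\lesssim\delta_1|T_P|\quad\text{and}\quad|G\cap3T_P|\lesssim\delta_2|T_P|.
\]

Partition $\mathbb R^n$ into cubes of side $h_j$. Call a cube crowded if the tiles of $\mathcal S$ whose tubes meet it have more than $L_1$ different intervals. By \eqref{count}, crowded cubes lie in $W$. So by \eqref{local} and \eqref{alpha}, the integral of $|\sum_{\mathcal S}g_P|^2$ over the crowded cubes is at most
\[
CL\sum_{P\in\mathcal S}\alpha_P^2|W\cap3T_P|\lesssim K^CL\delta_1\le K^{-22}.
\]
On the other cubes, use the Cauchy-Schwarz inequality and Lemma \ref{low}. The integral over their intersection with $G$ is at most
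\[
L_1\sum_J\int_G\Big|\sum_{P\in\mathcal S,\ I_P=J}g_P\Big|^2\lesssim K^CL_1\delta_2^{1/(2n)}\le K^{-22}.
\]
Taking square roots and summing over the levels gives \eqref{onG}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
First let $|B|\le2^K$ and let $f$ be regular. Sum Theorem \ref{key} over $t=K^{-2i}|B|$ for $0\le i<K$. The intervals of integration on the right have bounded overlap. The interval omitted on the left has length at most $1$, and $F\le\|\hat f\|_1\lesssim1$. Hence $\|F\|_2\lesssim(\log K)^4$. As $R$ varies within a leaf, $S_Rf$ changes uniformly by $O(2^{-K/2})$. So
\begin{equation}\label{reg}
\Big\|\sup_{R>0}|S_Rf|\Big\|_{L^2(B)}\lesssim(\log K)^4\|f\|_2.
\end{equation}

Let $\gamma$ be the supremum of the left side of \eqref{reg} over all $f$ of norm $1$ with spectrum in $\Omega$. It is finite. If the point $y$ defining the grids is chosen uniformly at random, each $\xi\in\Omega$ violates the regularity condition at some level with probability $O(1/K)$. So for a suitable $y$, any such $f$ is the orthogonal sum of a multiple of a regular function and a function of norm at most $1/2$. Thus $\gamma\le C(\log K)^4+\gamma/2$, and \eqref{reg} holds for all $f$ with spectrum in $\Omega$.

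For the general case, dilate so that $r=1$. For $k\ge1$, let $f_k$ be the projection of $f$ to $\{2^{k-1}<|\xi|\le2^k\}$. This annulus can be cut into $O(1)$ pieces, each inside a rotated and dilated copy of $\Omega$. So \eqref{reg}, with $K$ comparable to $k$, gives
\[
\Big\|\sup_R|S_Rf_k|\Big\|_{L^2(B)}\lesssim(\log(2+k))^4\|f_k\|_2.
\]
Pointwise,
\[
\sup_{R\le N}|S_Rf|\le C\|f\|_2+\sup_{k\ge0}|S_{2^k}f|+\Big(\sum_{2\le2^k\le2N}\sup_R|S_Rf_k|^2\Big)^{1/2}.
\]
The middle term is bounded on $L^2$ by the classical comparison with smooth means: those are dominated by the Hardy-Littlewood maximal function, and the differences are square summable by Plancherel's theorem. Taking norms in $L^2(B)$ completes the proof.
\end{proof}

\section{In Wiener amalgams}

The Wiener amalgam $W_n(L^2,\ell^\infty)$ is normed by the supremum of the $L^2$ norms over the unit lattice cubes. Let $\mathcal F^*g=\sup_{R>0}|\mathcal F(g\chi_{\{|\xi|\le R\}})|$ be the maximal Fourier operator for the filtration by balls, and put
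\[
w(\xi)=(\log\log(16+|\xi|))^8.
\]

\begin{theorem}\label{amalgam}
$\mathcal F^*$ is bounded from $L^2(w)$ to $W_n(L^2,\ell^\infty)$.
\end{theorem}
\begin{proof}
Let $N_k=\exp\exp(2^k)$ for $k\ge0$ and $N_{-1}=0$. Let $g_k$ be the restriction of $g$ to $N_{k-1}<|\xi|\le N_k$, where $w\ge c2^{8k}$. For every unit cube $Q$, Theorem \ref{main} gives
\begin{equation}\label{piece}
\|\mathcal F^*g_k\|_{L^2(Q)}\lesssim2^{4k}\|g_k\|_2.
\end{equation}
Now $\mathcal F^*g\le\sum_k|\mathcal Fg_k|+(\sum_k(\mathcal F^*g_k)^2)^{1/2}$. Both terms have norm in $L^2(Q)$ at most a multiple of $(\sum_k2^{8k}\|g_k\|_2^2)^{1/2}$, the first by the Cauchy-Schwarz inequality and the second by \eqref{piece}.
\end{proof}

\subsection{Application: Spherical Fourier integrals}

We use the localization principle of Carbery and Soria \cite{CS}: if $2\le q<2n/(n-1)$ and $f\in L^q(\mathbb R^n)$ vanishes on an open set, then $S_Rf\to0$ almost everywhere on that set.

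\begin{corollary}\label{integrals}
Let $n\ge2$.
\begin{itemize}
\item[{\rm(i)}] If $\hat f\in L^2(w)$, then $S_Rf\to f$ almost everywhere.
\item[{\rm(ii)}] If $f\in L^2$, then $S_Rf=o((\log\log R)^4)$ almost everywhere.
\item[{\rm(iii)}] Let $f\in L^q$ with $2\le q<2n/(n-1)$. Suppose that for some $a>4$, $\|f(\cdot+h)-f\|_q=O((\log\log(1/|h|))^{-a})$ as $h\to0$. Then $S_Rf\to f$ almost everywhere.
\end{itemize}
\end{corollary}
\begin{proof}
Part (i) follows from Theorem \ref{amalgam} and the density of compactly supported functions in $L^2(w)$.

For (ii), take $g(\xi)=\hat f(-\xi)$. By \eqref{piece}, $\sum_k2^{-8k}(\mathcal F^*g_k)^2$ is finite almost everywhere. At such points $\sup_{R\le N_k}|S_Rf|\le\sum_{i\le k}\mathcal F^*g_i=o(2^{4k})$.

For (iii), localization lets us multiply $f$ by a smooth, compactly supported function, and so assume $q=2$. Averaging Plancherel's identity for $f(\cdot+h)-f$ over $|h|\le1/R$ gives $\int_{|\xi|>R}|\hat f|^2=O((\log\log R)^{-2a})$. Thus $\|g_k\|_2=O(2^{-ak})$, and (i) applies.
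\end{proof}

\section{On the torus}

For $f\in L^2(\mathbb T^n)$, let $S_Rf(x)=\sum_{|k|\le R}\hat f(k)e^{2\pi ik\cdot x}$.

\begin{theorem}\label{torus}
If $n\ge2$ and $N\ge16$, then
\[
\Big\|\sup_{R\le N}|S_Rf|\Big\|_{L^2(\mathbb T^n)}\lesssim(\log\log N)^4\|f\|_{L^2(\mathbb T^n)}.
\]
\end{theorem}
\begin{proof}
We may assume $\hat f(k)=0$ for $|k|>N$. Take a Schwartz function $\eta$ with spectrum in the unit ball and $|\eta|\ge1$ near $0$. Put $g(x)=f(x)\eta(x/r)$, where $r=CN$ and $C$ is large. Then $\|g\|_{L^2(\mathbb R^n)}\lesssim r^{n/2}\|f\|_{L^2(\mathbb T^n)}$. Distinct values of $|k|\le N$ differ by at least $1/(2N)$. So each function $\eta(x/r)S_Rf(x)$ equals $S_{R'}g(x)$ for some $R'\le N+1$. Apply Theorem \ref{main} to $g$ on the ball of radius $r$ about $0$. That ball contains at least $cr^n$ unit lattice cubes on which $|\eta(x/r)|\ge1$, so periodicity gives the result.
\end{proof}

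\subsection{Application: A Weyl multiplier for multiple Fourier series}

\begin{corollary}
Let $n\ge2$ and $f\in L^2(\mathbb T^n)$. Then $S_Rf=o((\log\log R)^4)$ almost everywhere. If
\[
\sum_{k\in\mathbb Z^n}|\hat f(k)|^2(\log\log(16+|k|))^8<\infty,
\]
then $S_Rf\to f$ almost everywhere. This is the case if the $L^2$ modulus of continuity of $f$ is $O((\log\log(1/t))^{-a})$ for some $a>4$.
\end{corollary}
\begin{proof}
Repeat the proofs of Theorem \ref{amalgam} and Corollary \ref{integrals}, using Theorem \ref{torus} in place of Theorem \ref{main}. No localization is needed.
\end{proof}

\end{document}
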